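\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Two measures of maximal entropy]{Polynomials on the Berkovich line \\ with two measures of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider polynomials over a complete, algebraically closed non-archimedean field, acting on the Berkovich line.
Over every such field of positive residue characteristic, in particular over $\mathbb{C}_p$, we construct an open set of polynomials whose Julia sets carry exactly two ergodic measures of maximal entropy.
Thus, the uniqueness theorem of Lyubich and Ma\~n\'e fails in non-archimedean dynamics.
The two measures correspond to two fixed points of a pullback operator on the space of metrics on an interval.
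\end{abstract}

\maketitle

\section{Introduction}

In one-dimensional dynamics, one expects a transitive map of positive entropy to single out one invariant measure, namely the one whose entropy is largest.
For piecewise monotone maps of the interval this is a theorem of Hofbauer \cite{Ho2}.
For complex rational maps of degree $d \geq 2$, Lyubich \cite{Ly} and Ma\~n\'e \cite{Ma} proved that there is exactly one invariant probability measure of entropy $\log d$.

In this paper, we look at the same problem over a non-archimedean field, where the natural phase space is a tree.

\subsection{Entropy on the Berkovich line}

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value.
A rational map $f \in K(z)$ of degree $d \geq 2$ acts on the Berkovich projective line over $K$, and has a compact Julia set $J$.
A \emph{measure of maximal entropy} is an invariant probability measure whose entropy equals $h_{top}(f)$.

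The ergodic theory of these maps was founded by Favre and Rivera-Letelier \cite{FRL1}. They proved (\cite[Th\'eor\`eme C]{FRL1}) that
\begin{equation} \label{E:FRL}
h_{top}(f) = h_{top}(f\vert_J) \leq \log d,
\end{equation}
and gave examples where the inequality is strict and the equilibrium measure does not have maximal entropy.
Further examples, where $e^{h_{top}(f)}$ is not an integer, are due to Bajpai, Benedetto, Chen, Kim, Marschall, Onul and Xiao \cite{BBC}.

More recently, Favre and Rivera-Letelier \cite{FRL2} classified \emph{tame} maps, a class which contains all maps when the residue characteristic is zero.
For a tame map of positive entropy, either the Julia set lies in a segment, or the equilibrium measure lives on the classical points.
In the first case they prove that the measure of maximal entropy is unique, and in the second they point out that Lyubich's proof of uniqueness can be adapted.

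\subsection{Uniqueness}

These results do not cover general wildly ramified maps, and they leave open the following

\smallskip
\noindent \textbf{Question.} Can a rational map of positive entropy over a non-archimedean field have more than one measure of maximal entropy?

\smallskip
We show (Theorem \ref{T:main}) that it can, over \emph{every} field $K$ of residue characteristic $p > 0$.
We exhibit a nonempty open set of polynomials of degree $2p^7 + p^4 - 2p^3$ which have entropy $\log(p^7 + p^4 - p^3)$ and exactly two ergodic measures of maximal entropy on the Julia set.
One of these has full support and the other does not, although every nonempty open subset of $J$ is eventually mapped onto $J$.
Over $\mathbb{C}_p$, the coefficients can be taken to be algebraic numbers; for $p = 2$, the degree is $256$ and the entropy is $\log 136$.

We do not know the smallest degree in which uniqueness fails, nor whether more than two ergodic measures can occur.

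\subsection{Pulling back metrics}

Our method comes from Tiozzo \cite{Ti}. He studies interval maps through a pullback operator on the space of metrics, which is dual to the transfer operator with constant weight; the entropy is read off from a metric which is linearly expanded.

We apply this idea to an interval which parameterizes the radii of disks.
In the presence of wild ramification, the number of preimages of a disk depends on its radius (see Faber \cite{Fa} and Temkin \cite{Te}), and it is proportional to the derivative of the piecewise linear function which gives the radius of the preimages.
Hence, counting preimages amounts to pulling back a metric.
We choose the polynomial so that the images of the interval under these functions tile it exactly, and this determines the entropy.

In \cite{Ti}, convergence to a single limit comes from a spectral gap.
Our operator, on the other hand, has a neutral endpoint, and it fixes two metrics of unit length: one is concentrated at the endpoint, and the other has a density.
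The same coexistence is known for the equilibrium states of nonconstant potentials in the examples of Hofbauer \cite{Ho1} and for the intermittent maps of Pomeau and Manneville \cite{PM}.
Our construction of the density is modelled on the invariant cones of Liverani, Saussol and Vaienti \cite{LSV}.

\section{Pieces of the Julia set}

Let $v$ be the valuation of $K$, i.e. a positive multiple of $-\log|\cdot|$.
For $z \in K$ and $t \in \mathbb{R}$, we consider the \emph{disk}
$$B(z,t) := \{ z' \in K \ : \ v(z' - z) \geq t \},$$
and we call $t$ its \emph{depth}. For a polynomial $H = \sum H_k X^k$, we set
$$v_t(H) := \min_k \, (v(H_k) + kt).$$

We shall use the following standard facts (see \cite{Be}). Let $f$ be a polynomial of degree $d \geq 2$, and let $H(X) = f(z+X) - f(z)$.
Then $f$ maps $B(z,t)$ onto $B(f(z), v_t(H))$, and the degree of this map is the largest $k$ for which the minimum is attained.
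The disks which $f$ maps onto a given disk $B$ are the \emph{components} of $f^{-1}(B)$; they form a partition of $f^{-1}(B)$, and their degrees add up to $d$.

\subsection{Pieces}

Let $D := B(0,0)$. In this section, we assume that all components of $f^{-1}(D)$ lie in $D$ and have positive depth.
A \emph{piece of level $k$} is a component of $f^{-k}(D)$, and we denote as $N_k$ the number of such pieces.
We use the same letter for a disk and for the associated closed Berkovich disk.

\begin{lemma}
Every nested sequence $Q_0 \supset Q_1 \supset \dots$, where $Q_k$ is a piece of level $k$, has exactly one point of $J$ in its intersection.
This identifies $J$ with the inverse limit of the finite sets of pieces.
\end{lemma}

\begin{proof}
Recall that $J$ is the boundary of the filled Julia set $\mathcal{K} = \bigcap_k f^{-k}(D)$, taken in the Berkovich line \cite{Be}.
The boundary points $\zeta_k$ of the disks $Q_k$ converge to a point $x$, and $\bigcap Q_k$ consists of $x$ and the points below it in the tree.
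Since $f^k(\zeta_k) = \zeta_0 \notin f^{-1}(D)$, no $\zeta_k$ belongs to $\mathcal{K}$, hence $x \in J$.
Any other point of $\bigcap Q_k$ lies in an open disk contained in $\bigcap Q_k$, so it is interior to $\mathcal{K}$.
Finally, the pieces of each level cut $J$ into finitely many disjoint closed sets, so the resulting bijection is continuous, and $J$ is compact.
\end{proof}

Let $\mathcal{P}_k$ be the partition of $J$ into pieces of level $k$, and let $Q_k(x)$ be the piece of level $k$ which contains $x$.
The degree of $f$ on $Q_k(x)$ is non-increasing in $k$, and we denote its limit as $\deg(x)$.

\subsection{Inverse branches}

We refer to the elements of $\{1, \dots, d\}$ as \emph{labels}.

\begin{lemma} \label{L:labels}
There are continuous maps $g_1, \dots, g_d : J \to J$ with $f \circ g_j = \textup{id}$, each sending every piece into a piece of the next level, such that for any $x \in J$
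$$\# \{ j \ : \ g_j(f(x)) = x \} = \deg(x).$$
\end{lemma}

\begin{proof}
For each piece $Q$ and each label $j$ we choose a component $g_j(Q)$ of $f^{-1}(Q)$, so that each component is chosen as many times as its degree, and $g_j$ respects inclusions.
This can be done by induction on the level: if $Q' \subset Q$ and $\widetilde{Q}$ is a component of $f^{-1}(Q)$, the degrees of the components of $f^{-1}(Q')$ inside $\widetilde{Q}$ add up to the degree of $\widetilde{Q}$.
We then pass to the inverse limit.
\end{proof}

For a sequence $\omega = (\omega_0, \omega_1, \dots)$ of labels, let $\pi(\omega)$ be the point of $J$ which lies in all pieces $g_{\omega_0} \cdots g_{\omega_k}(D)$.
The map $\pi$ is continuous and semiconjugates the shift to $f$.

\subsection{Entropy}

Let $\mu$ be an invariant Borel probability measure on $J$. We denote as $P_\mu(x)$ the conditional probability of $x$ given $f(x)$, so that $P_\mu$ has sum $1$ on almost every fiber of $f$.
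The second part of the next lemma is a version of Rokhlin's formula; for the general facts on entropy which we use, see \cite{Wa}.

\begin{lemma} \label{L:entropy}
We have
$$h_{top}(f\vert_J) \leq \limsup_{k \to \infty} \frac{1}{k} \log N_k \qquad \textup{and} \qquad h_\mu(f) = - \int \log P_\mu \ d\mu.$$
\end{lemma}

\begin{proof}
Every open cover of $J$ is refined by some $\mathcal{P}_m$, and $\mathcal{P}_{m+k}$ refines $\bigvee_{i = 0}^{k} f^{-i} \mathcal{P}_m$.
This gives the first claim, as well as
\begin{equation} \label{E:upper}
h_\mu(f) \leq \limsup_{k \to \infty} \frac{1}{k} H_\mu(\mathcal{P}_k).
\end{equation}
Let $F := -\int \log P_\mu \ d\mu$, and let $\mathcal{B}$ be the Borel $\sigma$-algebra.
We have $h_\mu(f) \geq H_\mu(\mathcal{P}_m \mid f^{-1}\mathcal{B})$, and the right-hand side tends to $F$ as $m \to \infty$.

For the converse, note that
\begin{equation} \label{E:increment}
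H_\mu(\mathcal{P}_{k+1}) - H_\mu(\mathcal{P}_k) = H_\mu(\mathcal{P}_{k+1} \mid f^{-1}\mathcal{P}_k).
\end{equation}
Given $y \in J$, the number of components of $f^{-1}(Q_k(y))$ is non-decreasing and at most $d$, so it is constant for $k \geq k_0(y)$.
Let $\widetilde{Q}_1, \dots, \widetilde{Q}_r$ be the components for $k = k_0(y)$; each $\widetilde{Q}_i$ contains exactly one preimage $x_i$ of $y$.
For $k \geq k_0(y)$, the conditional probabilities of the components of $f^{-1}(Q_k(y))$ are the numbers $\mu(\widetilde{Q}_i \mid f^{-1}Q_k(y))$.
By the martingale theorem, applied to each of the countably many pieces, they converge to $P_\mu(x_i)$ for almost every $y$.
By bounded convergence, \eqref{E:increment} tends to $F$, and \eqref{E:upper} yields $h_\mu(f) \leq F$.
\end{proof}

\section{A family of wild polynomials}

From now on, $K$ has residue characteristic $p > 0$.
We choose $\varpi \in K$ with $0 < |\varpi| < 1$ and $|p| \leq |\varpi|^{p^7}$, and we normalize the valuation so that $v(\varpi) = 1$. Thus $v(p) \geq p^7$.
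Let us set
$$q := p^4, \qquad e := p^2(q-1), \qquad e' := p^2(q-2), \qquad \kappa := \frac{e'}{e} = 1 - \frac{1}{q-1},$$
$$s_* := p^3 - 1, \qquad C := (q-1)s_*, \qquad d := q + 2pe, \qquad \lambda := q + pe.$$
Since $K$ is algebraically closed, there are $\gamma_1, \gamma_2, \gamma_3 \in K$ with
$$v(\gamma_1) = -C, \qquad v(\gamma_2) = \kappa s_* - p^2 + 1 > 0, \qquad v(\gamma_3) = -\kappa C.$$
Let $A(z) := z^p - z - 1$ and $E(z) := (z-1)^{p^3} - \varpi$, and define
\begin{align*}
f_1(z) & := \gamma_1 \, z^q \, (z-1)^{pe} \, A(z)^e, \\
f_2(z) & := \gamma_2 \, z^q \, (z-1)^{pe} \, A(z)^p, \\
f_3(z) & := \gamma_3 \, z^{q-1} \, (z-1)^{pe'+1} \, A(z)^{e'+1} \, E(z).
\end{align*}
The degree of $f_1$ is $d$, and those of $f_2$ and $f_3$ are smaller.

\begin{definition}
We denote as $\mathcal{U}$ the set of polynomials
$$f = f_1 + f_2 + f_3 + R,$$
where $R$ has degree at most $d$ and all its coefficients have valuation at least $p^4$.
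\end{definition}

This is an open subset of the space of polynomials of degree $d$.
If $K = \mathbb{C}_p$, we may take $R = 0$ and let $\varpi$ and the $\gamma_i$ be rational powers of $p$.
For the rest of the paper we fix $f \in \mathcal{U}$.

\subsection{Disks around the origin}

We call \emph{centers} the points $0$, $1$ and the $p$ roots of $A$. They lie in $D$, in distinct residue classes.
Let $d_\alpha$ be the order of vanishing of $f_1$ at the center $\alpha$, which is $q$, $pe$ and $e$ respectively.
For $0 \leq s < s_*$, set
$$\ell = \ell_\alpha(s) := \frac{s + C}{d_\alpha}.$$
One checks that $\ell \geq 1 - p^{-3}$ in all cases, and that
\begin{equation} \label{E:ell}
\ell < s_* \ \textup{ if } \alpha = 0, \qquad \ell < 1 \ \textup{ if } \alpha = 1, \qquad \ell < p \ \textup{ if } A(\alpha) = 0.
\end{equation}
Moreover, $s/(q-1) < 1/p$. At any point $z$ with $v(z - \alpha) = \ell$, we have the following valuations.
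\begin{equation} \label{E:table}
\begin{array}{c|c|c|c}
 & v(f_1(z)) & v(f_2(z)) & v(f_3(z)) \\ \hline
\alpha = 0 & s & > C & s + s_* - \ell \\
\alpha = 1 & s & > C & \kappa s + \ell + 1 \\
A(\alpha) = 0 & s & p \ell + \kappa s_* - p^2 + 1 & \kappa s + \ell
\end{array}
\end{equation}
Here we used that $v(E(z)) = 1$ for $\alpha = 1$, while $v(E(z)) = 0$ for the other centers.

\begin{lemma} \label{L:origin}
For $0 \leq s < s_*$, the components of $f^{-1}(B(0,s))$ are the disks $B(\alpha, \ell_\alpha(s))$, with degrees $d_\alpha$.
If $z$ lies in such a disk and $v(f(z)) = s$, then $v(z - \alpha) = \ell_\alpha(s)$.
\end{lemma}

\begin{proof}
We claim that all entries in the last two columns of \eqref{E:table} are larger than $s$.
For the last column, this follows from \eqref{E:ell} and $\ell > s/(q-1)$. The quantity $p\ell + \kappa s_* - p^2 + 1 - s$ is decreasing in $s$, and its value at $s = s_*$ is
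$$\frac{(p^3-1)^2}{p^4-1} - (p^2 - 1) = \frac{p^2(p-1)^2}{p^4-1} > 0.$$
This proves the claim. Hence $f(\alpha + X) = \gamma X^{d_\alpha} + H(X)$, with $v(\gamma) = -C$ and $v_\ell(H) > s$.
Both statements follow, as the numbers $d_\alpha$ add up to $d$.
\end{proof}

Taking $s = 0$, we see that the results of Section 2 apply to $f$.
We denote as $D_a$ the piece of level $1$ which contains $0$, as $D_b$ the one which contains $1$, and as $D_c$ the union of the other $p$.
Accordingly, we divide points of $J$ and labels into three \emph{classes} $a, b, c$; there are $q$, $pe$ and $pe$ labels in these classes.

The piece of level $n$ which contains $0$ is $B(0,s_n)$, where
$$s_n := s_*(1 - q^{-n}), \qquad \textup{so that} \qquad s_{n+1} = \ell_0(s_n).$$

\subsection{Disks away from the origin}

\begin{definition}
Let $n \geq 0$ be an integer and $1 - p^{-3} \leq w \leq p+1$. A disk $B(z,t)$ has \emph{type} $(n,w)$ if
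$$v(z) = s_n \qquad \textup{and} \qquad t = w + \kappa s_n.$$
\end{definition}

Note that in this case $0 < t - s_n \leq p+1$, so the disk does not contain $0$.
Let $\epsilon_n := \kappa(s_* - s_n) = \kappa s_* q^{-n}$, and define the convex, increasing functions
\begin{align*}
\psi(w) & := \max \Big\{ 1 + \frac{w-1}{p^3}, \ w - 1 \Big\}, \\
\psi_n(w) & := \max \Big\{ p + \frac{w-1}{p^2}, \ p + \frac{w - 1 - \epsilon_n}{p}, \ w \Big\}.
\end{align*}
They map $[1 - p^{-3}, p+1]$ into itself. Throughout, $\psi'$ and $\psi_n'$ denote \emph{left} derivatives.

\begin{proposition} \label{P:disks}
The preimage of a disk of type $(n,w)$ has the following components:
\begin{enumerate}
\item[(a)] $q$ disks in $D_a$, of type $(n+1, w)$ and degree $1$;
\item[(b)] $pe \, \psi'(w)$ disks in $D_b$, of type $(0, \psi(w))$ and degree $1/\psi'(w)$;
\item[(c)] $pe \, \psi_n'(w)$ disks in $D_c$, of type $(0, \psi_n(w))$ and degree $1/\psi_n'(w)$.
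\end{enumerate}
\end{proposition}

\begin{proof}
Write $s = s_n$, and let $t' = w + \kappa s$ be the depth of the given disk.
Let $z$ be a point in its preimage. By Lemma \ref{L:origin}, there is a center $\alpha$ with $v(z - \alpha) = \ell = \ell_\alpha(s)$.
Let $t > \ell$ and $\tau := t - \ell$. We expand $f(z+X) - f(z)$, and call a polynomial in $X$ \emph{negligible} if its valuation $v_t$ is larger than $t'$.

We have $t' < p^4 < C$ and $v(p\gamma_i) \geq p^7 - C > p^4$.
Hence the contribution of $R$ is negligible, and up to negligible terms we may expand the powers in $f_1, f_2, f_3$ as in characteristic $p$.
A factor $(z - \beta)^{p^k m}$, where $\beta$ is a center and $p \nmid m$, is then multiplied by
$$\Big( 1 + \Big( \frac{X}{z - \beta} \Big)^{p^k} \Big)^m.$$
If $\beta = \alpha$, this is $1$, plus a monomial of degree $p^k$ and valuation $p^k \tau$, plus terms of larger valuation.
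If $\beta \neq \alpha$, it differs from $1$ by terms of valuation at least $p^k t$.
Likewise, $E(z)$ is multiplied by $1$ plus a term of valuation at least $p^3 t - 1 > t$.

Thus, $f_i(z+X) - f_i(z)$ contains a \emph{main monomial} of degree $p^k$ and valuation $v(f_i(z)) + p^k \tau$, where $p^k$ is the largest power of $p$ dividing the order of $f_i$ at $\alpha$.
Each of the other terms is negligible or has larger valuation than the main monomial. Indeed:
\begin{itemize}
\item for $f_3$, we have $p^k = 1$ and $t > \tau$;
\item for $f_1$, the centers $\beta \neq \alpha$ give terms of valuation at least
$$s + p^2 t \geq s + p^2 - \tfrac{1}{p} > s + p + 1 \geq t';$$
\item for $f_2$ and $A(\alpha) = 0$, we have $p^k = p$ and all exponents are multiples of $p$; for $\alpha \in \{0,1\}$, the whole contribution of $f_2$ is negligible by \eqref{E:table}.
\end{itemize}
It remains to choose $t$ so that the smallest valuation of a main monomial is $t'$.
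Then $B(z,t)$ is the component containing $z$, and its degree is the largest degree of a main monomial of valuation $t'$.

(a) Let $\alpha = 0$, so $\ell = s_{n+1}$, and take $t = w + \kappa \ell$. Then $\tau = w - \ell/(q-1) > 0$.
The main monomial of $f_3$ has degree $1$ and valuation
$$s + s_* - \ell + \tau = s + s_* + w - \frac{s + C}{q-1} = t'.$$
That of $f_1$ has valuation $s + q\tau$, which is larger by $(q-1)w - s_* > 0$.

(b) Let $\alpha = 1$. By \eqref{E:table}, the main monomials of $f_1$ and $f_3$ have degrees $p^3$ and $1$, and valuations
$$\kappa s + 1 + p^3(t-1) \qquad \textup{and} \qquad \kappa s + t + 1.$$
Their minimum is $\kappa s + \psi^{-1}(t)$, so we take $t = \psi(w)$, and the degree is $1/\psi'(w)$.

(c) Let $A(\alpha) = 0$. The main monomials of $f_1, f_2, f_3$ have degrees $p^2$, $p$ and $1$, and valuations
$$\kappa s + 1 + p^2(t-p), \qquad \kappa s + 1 + \epsilon_n + p(t-p), \qquad \kappa s + t.$$
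Their minimum is $\kappa s + \psi_n^{-1}(t)$, so we take $t = \psi_n(w)$, and the degree is $1/\psi_n'(w)$.

In (b) and (c) the chosen $t$ does satisfy $\tau > 0$, because the valuation $s + p^k \tau$ coming from $f_1$ is at least $t' > s$.
In these two cases $v(z) = 0$, which gives the types.
Finally, the degrees of the components in $D_a$, $D_b$, $D_c$ add up to $q$, $pe$, $pe$, which gives their number.
\end{proof}

\subsection{Types of Julia points}

By Lemma \ref{L:origin} and \eqref{E:ell}, a component of $f^{-1}(B(0,s_n))$ in $D_b$ or $D_c$ has a type $(0,w)$, where
\begin{equation} \label{E:start}
w < 1 \ \textup{ in } D_b, \qquad w < p \ \textup{ in } D_c.
\end{equation}
By Proposition \ref{P:disks} and induction, every piece which does not contain $0$ has a type.

Let $J_0$ be the set of points of $J$ whose orbit leaves $D_a$ infinitely often.
Its complement in $J$ is countable, as only one point of $J$ lies in all the pieces $B(0,s_n)$.
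For $x \in J_0$, let $n(x)$ be the least $n \geq 0$ with $f^n(x) \notin D_a$.
For $k > n(x)$ the piece $Q_k(x)$ has type $(n(x), w_k)$, and $w_k$ increases to a limit $w(x)$.
We call $\theta(x) := (n(x), w(x))$ the \emph{type} of $x$.

Since $\psi(w) - 1 \geq (w-1)/p^3$ and $\psi_n(w) > 1$ on the range of types, the number $w(x)$ belongs to
$$I := [1, p+1].$$
As $\psi'$ and $\psi_n'$ are left-continuous, we can pass to the limit in Proposition \ref{P:disks}.

\begin{corollary} \label{C:points}
The preimages of a point of $J_0$ of type $(n,w)$ have the numbers, classes, types and degrees listed in Proposition \ref{P:disks}.
\end{corollary}

In particular, all preimages in a given class have the same degree. By Lemma \ref{L:labels}, \emph{choosing a label uniformly in a class chooses a preimage uniformly in that class}.

\section{The pullback operator}

The polynomial has been chosen so that the following two properties hold. First, for every $n$,
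\begin{equation} \label{E:tile}
\psi(I) = [1,p] \qquad \textup{and} \qquad \psi_n(I) = [p, p+1].
\end{equation}
Second, $\psi_n$ is the identity near $p+1$, on an interval which shrinks as $n \to \infty$. More precisely, for $0 \leq y \leq p$,
\begin{equation} \label{E:gap}
p + 1 - \psi_n(p+1-y) \leq \min \Big\{ y, \ \frac{y + \epsilon_n}{p} \Big\}.
\end{equation}
Let us set $\rho := q/\lambda$ and $r_n := (1-\rho)\rho^n$. Note that $1 - \rho = pe/\lambda$ and $\sum_{n \geq 0} r_n = 1$.

\subsection{The transfer operator}

For a function $\varphi \geq 0$ on $\mathbb{N} \times I$, we define
$$(\mathcal{L}\varphi)(n,w) := q \, \varphi(n+1,w) + pe \, \psi'(w) \, \varphi(0,\psi(w)) + pe \, \psi_n'(w) \, \varphi(0, \psi_n(w)).$$
This is the sum of $\varphi$ over the preimages of a disk, or a point, of type $(n,w)$, counted without multiplicity.
Let $m_0$ be the probability measure on $\mathbb{N} \times I$ which is the product of $(r_n)$ with normalized length.

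\begin{lemma} \label{L:length}
For any measurable $\varphi \geq 0$ we have $\int \mathcal{L}\varphi \ dm_0 = \lambda \int \varphi \ dm_0$.
\end{lemma}

\begin{proof}
By \eqref{E:tile} and a change of variable, for each $n$ the integral over $I$ of the last two terms of $\mathcal{L}\varphi$ is $pe \int_I \varphi(0,w) \ dw$.
The claim follows from $q r_n = \lambda r_{n+1}$ and $pe = \lambda r_0$.
\end{proof}

\begin{corollary} \label{C:upper}
We have $h_{top}(f\vert_J) \leq \log \lambda$.
\end{corollary}

\begin{proof}
Let $B \subset D$ be a disk of type $(n,w)$, with $w \in I$. Every piece of level $k$ contains a component of $f^{-k}(B)$, so $N_k \leq (\mathcal{L}^k 1)(n,w)$.
Integrating against $m_0$ gives $N_k \leq \lambda^k$, and we apply Lemma \ref{L:entropy}.
\end{proof}

\subsection{Linearly expanded metrics}

As in \cite{Ti}, a \emph{metric} on $I$ is a function $m$ which gives a non-negative length to each closed subinterval, and is additive on adjacent intervals.
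Its pullback under an increasing map $\chi : I \to I$ is $(\chi^\star m)(L) := m(\chi(L))$. We consider the operator
$$\mathcal{T} := \psi^\star + \sum_{n \geq 0} r_n \, \psi_n^\star,$$
which by \eqref{E:tile} preserves the total length $m(I)$.

One fixed point of $\mathcal{T}$ is the metric which gives length $1$ to the nondegenerate intervals ending at $p+1$, and length $0$ to all others.
We now find a second one. Here we use that $q < \lambda < q^2$, which means that
$$\rho = q^{-\xi} \qquad \textup{for some } 0 < \xi < 1.$$

\begin{proposition} \label{P:metric}
There is a metric $m$ with $m(I) = 1$ and $\mathcal{T}m = m$, such that the function $w \mapsto m([1,w])$ is continuous and convex on $I$.
\end{proposition}

\begin{proof}
For $M \geq 1$, let $\mathcal{C}$ be the set of metrics with $m(I) = 1$ for which $w \mapsto m([1,w])$ is convex and
$$m([p+1-y, p+1]) \leq M y^{1-\xi} \qquad \textup{for } 0 \leq y \leq p.$$
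This set is convex and contains normalized length. Its distribution functions are equicontinuous, so it is compact for uniform convergence, and $\mathcal{T}$ is continuous on it.
By Schauder's theorem, it suffices to show that $\mathcal{T}(\mathcal{C}) \subseteq \mathcal{C}$ for large $M$.

Convexity is preserved, because $\psi$ and $\psi_n$ are convex and increasing.
Let $m \in \mathcal{C}$, let $0 < y \leq p$, and set $L := [p+1-y, p+1]$.
By convexity, the density of $m$ on $[1,p]$ is at most $m([p,p+1]) \leq 1$, hence
$$m(\psi(L)) \leq y.$$
Let $n_0$ be the least $n$ with $\epsilon_n \leq y/2$. Since $\epsilon_0 > p/2$, we have $n_0 \geq 1$ and $q^{-n_0} > y/(2qs_*)$, thus
$$\sum_{n \geq n_0} r_n = \rho^{n_0} \geq c_0 \, y^\xi, \qquad \textup{where } c_0 := (2qs_*)^{-\xi}.$$
By \eqref{E:gap}, the interval $\psi_n(L)$, which ends at $p+1$, has Euclidean length at most $y$ for all $n$, and at most $3y/4$ for $n \geq n_0$. Therefore
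$$(\mathcal{T}m)(L) \leq y + M y^{1-\xi} - c_0 \big( 1 - (3/4)^{1-\xi} \big) M y,$$
which is at most $M y^{1-\xi}$ if $M$ is large.
\end{proof}

Let $I^\circ := (1, p+1)$, and note that $\psi$ and all $\psi_n$ map $I^\circ$ into itself.

\begin{corollary} \label{C:eigen}
There is a function $\varphi : \mathbb{N} \times I^\circ \to (0,\infty)$, non-decreasing in $w$, such that $\mathcal{L}\varphi = \lambda \varphi$ at every point and $\int \varphi \ dm_0 < \infty$.
\end{corollary}

\begin{proof}
Let $u$ be the left derivative of $w \mapsto m([1,w])$. It is finite and non-decreasing on $I^\circ$, and has integral $1$. Define
$$\varphi(n,w) := \psi'(w) \, u(\psi(w)) + \sum_{k \geq 0} r_k \, \psi_{n+k}'(w) \, u(\psi_{n+k}(w)).$$
Taking left derivatives in $\mathcal{T}m = m$, term by term as the summands are convex, we get $\varphi(0,w) = u(w)$.
Moreover, by definition
$$\varphi(n,w) = \rho \, \varphi(n+1,w) + (1-\rho) \big( \psi'(w) u(\psi(w)) + \psi_n'(w) u(\psi_n(w)) \big).$$
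Hence $\varphi$ is finite and $\mathcal{L}\varphi = \lambda\varphi$. It is clearly non-decreasing in $w$, and by \eqref{E:tile} we have $\int_I \varphi(n,w) \ dw = 1$ for every $n$.

Let $w_0 < p+1$ be the infimum of the set where $u > 0$, and suppose $w_0 > 1$.
By \eqref{E:gap} we have $\psi_n(w_0) > w_0$ for large $n$. Then $\psi_n(w) > w_0$ for some $w < w_0$, and $u(w) \geq r_n \psi_n'(w) u(\psi_n(w)) > 0$, a contradiction.
So $u$ is positive on $I^\circ$, and so is $\varphi$.
\end{proof}

\section{Measures of maximal entropy}

We can now prove the main result.

\begin{theorem} \label{T:main}
Let $K$ have residue characteristic $p > 0$, and let $f \in \mathcal{U}$. Then:
\begin{enumerate}
\item the topological entropy of $f$ is $\log \lambda$, where $\lambda = p^7 + p^4 - p^3$;
\item the map $f : J \to J$ has exactly two ergodic measures of maximal entropy, $\mu_0$ and $\mu_1$;
\item the measure $\mu_1$ has full support in $J$, while $\mu_0(D_b) = 0$.
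\end{enumerate}
\end{theorem}

The two measures correspond to the two fixed points of $\mathcal{T}$, and we treat them in turn.

\subsection{The measure at the endpoint}

There are exactly $\lambda$ labels of class $a$ or $c$. Let $\mu_0$ be the image under $\pi$ of the uniform Bernoulli measure on sequences of these labels.
It is invariant and ergodic, and $\mu_0(D_b) = 0$.

\begin{lemma} \label{L:top}
We have $w(x) = p+1$ for $\mu_0$-almost every $x$, and $h_{\mu_0}(f) = \log \lambda$.
Any other invariant measure carried by $\{ w = p+1 \}$ has smaller entropy.
\end{lemma}

\begin{proof}
Let $y(x) := p + 1 - w(x) \in [0,p]$. By Corollary \ref{C:points} and \eqref{E:gap}, we have $y(x) \leq y(f(x))$ if $x$ has class $a$ or $c$, and
$$y(x) \leq \frac{y(f(x)) + \epsilon_N}{p} \qquad \textup{if } x \textup{ has class } c \textup{ and } n(f(x)) \geq N.$$
For each $N$, the latter case occurs infinitely often along $\mu_0$-almost every orbit.
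Hence $y \leq \epsilon_N/(p-1)$ almost everywhere, and letting $N \to \infty$ gives $y = 0$.

Now, $\psi_n'(p+1) = 1$ and $\psi(p+1) = p$. So a point with $w = p+1$ has exactly $\lambda$ preimages with $w = p+1$: they are those of class $a$ or $c$, and each has degree $1$.
By Lemma \ref{L:entropy}, an invariant measure $\mu$ on $\{w = p+1\}$ has entropy at most $\log \lambda$, with equality if and only if $P_\mu = 1/\lambda$ almost everywhere.
This means that its backward orbits are obtained by applying the maps $g_j$ with independent, uniform labels of class $a$ or $c$; that is, $\mu = \mu_0$.
\end{proof}

\subsection{The measure with a density}

Let $J_1 := \{ x \in J_0 \ : \ w(x) \in I^\circ \}$. By Corollary \ref{C:points}, $f^{-1}(J_1) = J_1$.
With $\varphi$ as in Corollary \ref{C:eigen}, we define for $x \in J_1$
$$P(x) := \frac{\varphi(\theta(x))}{\lambda \, \varphi(\theta(f(x)))}.$$
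This function is positive and has sum $1$ on every fiber. The next argument goes back to Ledrappier \cite{Le}.

\begin{lemma} \label{L:jensen}
An invariant measure $\mu$ carried by $J_1$ has entropy $\log \lambda$ if and only if $P_\mu = P$ almost everywhere.
\end{lemma}

\begin{proof}
The function $\log(\lambda P)$ is a coboundary, and it is bounded above. Its Birkhoff averages tend to $0$ in measure, so by the ergodic theorem it is integrable, with integral $0$.
By Lemma \ref{L:entropy},
$$h_\mu(f) - \log \lambda = \int \log \frac{P}{P_\mu} \ d\mu.$$
By Jensen's inequality on each fiber, this is at most $0$, with equality if and only if $P_\mu = P$.
\end{proof}

The function $P$ induces a Markov chain on the set of types $\mathbb{N} \times I^\circ$.
From $(n,w)$, the chain makes a step of class $a$, $b$ or $c$, to $(n+1,w)$, $(0,\psi(w))$ or $(0,\psi_n(w))$.
The probabilities of these steps are the three terms of $(\mathcal{L}\varphi)(n,w)$, divided by $\lambda \varphi(n,w)$.
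We define the \emph{slope} of the step to be $1$, $\psi'(w)$ or $\psi_n'(w)$ respectively; a slope which is not $1$ is at most $1/p$.

To each step we attach a label $j$, chosen uniformly in its class.
By the remark following Corollary \ref{C:points}, if $x \in J_1$ has type $(n,w)$, then $g_j(x)$ is a random preimage of $x$ with law $P$.

\begin{lemma} \label{L:exist}
There is an invariant measure $\mu_1$, carried by $J_1$, with $P_{\mu_1} = P$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:length}, the finite measure $\varphi \, m_0$ is stationary for the chain.
Let $\theta_k = (n_k, w_k)$, for $k \in \mathbb{Z}$, be the corresponding stationary process, and let $j_k$ be the label of the step from $\theta_{k-1}$ to $\theta_k$. Set
$$x_k := \pi(j_k, j_{k-1}, j_{k-2}, \dots),$$
so that $x_k = g_{j_k}(x_{k-1})$. The law $\mu_1$ of $x_0$ is invariant.
It is enough to show that $\theta(x_0) = \theta_0$ almost surely, since then, given the past up to time $0$, the point $x_1$ is a preimage of $x_0$ with law $P$.

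The integer $n_k$ counts the steps of class $a$ since the last step of another class. Hence $x_k \in J_0$ and $n(x_k) = n_k$.

Next, every piece $g_{j_k} \cdots g_{j_{k-i}}(D)$ either contains $0$ or has type $(n_k, w)$ with $w \leq w_k$.
This follows by induction on $i$ from Proposition \ref{P:disks}, using \eqref{E:start} and \eqref{E:tile} at the step where the piece stops containing $0$.
Thus $w(x_k) \leq w_k$. The sequences $w(x_k)$ and $w_k$ are obtained by applying the same convex maps, hence for any $i \geq 1$
\begin{equation} \label{E:slopes}
0 \leq w_0 - w(x_0) \leq p \prod_{-i < k \leq 0} (\textup{slope of the step from } \theta_{k-1} \textup{ to } \theta_k).
\end{equation}

Let $S^-$ be the event that all steps with $k \leq 0$ have slope $1$, and $S^+$ the same event for $k \geq 1$.
By Poincar\'e recurrence they agree up to a null set, so the conditional probability of $S^+$ given the past is $1$ on $S^-$.
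However, from any state $(n,w)$ the chain can make $N$ steps of class $a$ and then one of class $c$.
For large $N$ we have $\psi_{n+N}(w) > w$ by \eqref{E:gap}, so the last step has slope less than $1$.
Therefore $S^-$ is null. By recurrence, almost surely infinitely many steps with $k \leq 0$ have slope at most $1/p$, and \eqref{E:slopes} gives $w(x_0) = w_0$.
\end{proof}

\begin{lemma} \label{L:unique}
There is at most one ergodic measure $\mu$ carried by $J_1$ with $P_\mu = P$.
\end{lemma}

\begin{proof}
Let $\mu$ be such a measure. Its backward orbits are generated by the chain with labels, and $\mu$ is the image under $\pi$ of the resulting stationary sequence of labels.
Given the classes of the steps, the labels are independent and uniform.
Hence $\mu$ is determined by the frequencies of finite words in the sequence of classes along a typical backward orbit.
Let $\Omega_\mu$ be the set of sequences in $\{a,b,c\}^{\mathbb{N}}$ with these frequencies; it does not depend on any finite number of coordinates.

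Let $\mathbb{P}_\theta$ be the law of the sequence of classes when the chain starts at $\theta$.
By the ergodic theorem, $\mathbb{P}_{\theta(x)}(\Omega_\mu) = 1$ for $\mu$-almost every $x$. We fix such an $x$ with $n(x) = 0$, and write $w = w(x)$.

The probability of a given word of length $k$ under $\mathbb{P}_{(0,w)}$ is a fraction with denominator $\lambda^k \varphi(0,w)$.
Its numerator is a constant, times the product of the slopes of the steps, times the value of $\varphi$ at the final state.
All these factors are non-decreasing in $w$. Therefore
\begin{equation} \label{E:dominate}
\mathbb{P}_{(0,w')} \geq \frac{\varphi(0,w)}{\varphi(0,w')} \, \mathbb{P}_{(0,w)} \qquad \textup{for } w \leq w' < p+1.
\end{equation}
By \eqref{E:gap}, from any state the chain reaches with positive probability a state $(0,w')$ with $w' \geq w$: it suffices to repeat many times a long run of steps of class $a$ followed by a step of class $c$.
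So \eqref{E:dominate} yields $\mathbb{P}_\theta(\Omega_\mu) > 0$ for every $\theta$.

If $\mu'$ is a second such measure, then $\mathbb{P}_\theta(\Omega_{\mu'}) = 1$ for some $\theta$. Thus $\Omega_\mu$ and $\Omega_{\mu'}$ intersect, the frequencies agree, and $\mu = \mu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Corollary \ref{C:upper}, Lemma \ref{L:top} and the variational principle, $h_{top}(f\vert_J) = \log \lambda$. Together with \eqref{E:FRL}, this proves (1).

By Lemmas \ref{L:jensen} and \ref{L:exist}, $\mu_1$ has maximal entropy. Hence almost all its ergodic components have maximal entropy, and they are carried by $J_1$.
By Lemmas \ref{L:jensen} and \ref{L:unique} they coincide, so $\mu_1$ is ergodic.
Since $P$ is positive and each piece of level $k$ is mapped onto $D$ by $f^k$, every piece has positive $\mu_1$-measure. This proves (3), and in particular $\mu_0 \neq \mu_1$.

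Finally, let $\mu$ be any ergodic measure of entropy $\log \lambda$. It has no atoms, so it is carried by $J_0$.
The sets $\{ w = 1 \}$, $J_1$ and $\{ w = p+1 \}$ form a partition of $J_0$ into forward invariant sets, hence one of them has full measure.
A point with $w = 1$ has only $q + pe/p^3 = 2q - 1 < \lambda$ preimages with $w = 1$, so the first case is excluded by Lemma \ref{L:entropy}.
In the second case $\mu = \mu_1$ by Lemmas \ref{L:jensen} and \ref{L:unique}, and in the third $\mu = \mu_0$ by Lemma \ref{L:top}. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem[BBC+]{BBC}
D. Bajpai, R. L. Benedetto, R. Chen, E. Kim, O. Marschall, D. Onul and Y. Xiao,
\emph{Non-archimedean connected Julia sets with branching},
Ergodic Theory Dynam. Systems 37 (2017), 59--78.

\bibitem[Be]{Be}
R. L. Benedetto, \emph{Dynamics in one non-archimedean variable},
Graduate Studies in Mathematics 198, Amer. Math. Soc., 2019.

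\bibitem[Fa]{Fa}
X. Faber, \emph{Topology and geometry of the Berkovich ramification locus for rational functions, II},
Math. Ann. 356 (2013), 819--844.

\bibitem[FRL1]{FRL1}
C. Favre and J. Rivera-Letelier, \emph{Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique},
Proc. Lond. Math. Soc. 100 (2010), 116--154.

\bibitem[FRL2]{FRL2}
C. Favre and J. Rivera-Letelier, \emph{Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne},
arXiv:2504.20280.

\bibitem[Ho1]{Ho1}
F. Hofbauer, \emph{Examples for the nonuniqueness of the equilibrium state},
Trans. Amer. Math. Soc. 228 (1977), 223--241.

\bibitem[Ho2]{Ho2}
F. Hofbauer, \emph{On intrinsic ergodicity of piecewise monotonic transformations with positive entropy},
Israel J. Math. 34 (1979), 213--237.

\bibitem[Le]{Le}
F. Ledrappier, \emph{Principe variationnel et syst\`emes dynamiques symboliques},
Z. Wahrscheinlichkeitstheorie Verw. Gebiete 30 (1974), 185--202.

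\bibitem[LSV]{LSV}
C. Liverani, B. Saussol and S. Vaienti, \emph{A probabilistic approach to intermittency},
Ergodic Theory Dynam. Systems 19 (1999), 671--685.

\bibitem[Ly]{Ly}
M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere},
Ergodic Theory Dynam. Systems 3 (1983), 351--385.

\bibitem[Ma]{Ma}
R. Ma\~n\'e, \emph{On the uniqueness of the maximizing measure for rational maps},
Bol. Soc. Brasil. Mat. 14 (1983), 27--43.

\bibitem[PM]{PM}
Y. Pomeau and P. Manneville, \emph{Intermittent transition to turbulence in dissipative dynamical systems},
Comm. Math. Phys. 74 (1980), 189--197.

\bibitem[Te]{Te}
M. Temkin, \emph{Metric uniformization of morphisms of Berkovich curves},
Adv. Math. 317 (2017), 438--472.

\bibitem[Ti]{Ti}
G. Tiozzo, \emph{Metrics on trees I. The tower algorithm for interval maps},
arXiv:2112.02398.

\bibitem[Wa]{Wa}
P. Walters, \emph{An introduction to ergodic theory},
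Graduate Texts in Mathematics 79, Springer, 1982.

\end{thebibliography}

\end{document}
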